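\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathtools,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cK}{\mathcal K}
\newcommand{\cX}{\mathcal X}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}

\title[Arbitrary Energy Transfers at Prescribed Masses]
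{Arbitrary Energy Transfers at Prescribed Masses for a Coupled Cubic
Schr\"odinger System with Partial Confinement}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the partially confined cubic system
\[
\begin{cases}
-\ii\partial_t\Phi_1-\Delta\Phi_1+|y|^2\Phi_1=\mu_1|\Phi_1|^2\Phi_1+2\beta|\Phi_2|^2\Phi_1,\\
-\ii\partial_t\Phi_2-\Delta\Phi_2+|y|^2\Phi_2=\mu_2|\Phi_2|^2\Phi_2+2\beta|\Phi_1|^2\Phi_2,
\end{cases}
\]
on $\R^2_y\times\R_z$, with arbitrary nonzero real coefficients and arbitrary prescribed masses. We ask how the masses can move among the levels of the transverse oscillator. We prove that every continuous curve of Poisson mixtures with constant total energy is followed, to any accuracy and after a linear change of time, by the level distributions of a solution of small amplitude. No external forcing is used. At large scales this gives a complete classification: a continuous curve of distributions is a limit of such solutions if and only if it conserves the energy. In particular, data that are bounded in any fixed Sobolev space can send an arbitrarily large proportion of their excitation energy to arbitrarily high levels, while their mass condenses in the lowest level. As an application, generic smooth solutions near the orbitally stable normalized ground states are unbounded in every Sobolev space above the energy space. The results also hold for the scalar Gross-Pitaevskii equation.
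\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Write $x=(y,z)\in\R^2\times\R$. We study the dynamics of the system
\begin{equation}\label{eq:system}
\begin{cases}
-\ii\partial_t\Phi_1-\Delta\Phi_1+|y|^2\Phi_1=\mu_1|\Phi_1|^2\Phi_1+2\beta|\Phi_2|^2\Phi_1,\\
-\ii\partial_t\Phi_2-\Delta\Phi_2+|y|^2\Phi_2=\mu_2|\Phi_2|^2\Phi_2+2\beta|\Phi_1|^2\Phi_2,
\end{cases}
\end{equation}
at prescribed masses
\begin{equation}\label{eq:masses}
\int_{\R^3}|\Phi_1|^2\dd x=a_1,\qquad \int_{\R^3}|\Phi_2|^2\dd x=a_2 .
\end{equation}
The coefficients $\mu_1,\mu_2,\beta$ are nonzero real numbers, and $a=(a_1,a_2)\in(0,\infty)^2$. The system models a two-component Bose-Einstein condensate in a cigar-shaped trap, as well as light in a multimode fiber with a parabolic index profile. Positive coefficients describe attraction.

Set $H=-\Delta_y+|y|^2$ and $A=H-\partial_z^2$. Let $\cH_\sigma$ be the domain of $A^{\sigma/2}$, with norm $\|A^{\sigma/2}\cdot\|_2$, and let $\cH_\infty=\bigcap_\sigma\cH_\sigma$ carry its Fr\'echet topology. Functions are complex valued, and the same symbols are used for pairs. The energy space is $\cH_1$, and $\cS_a\subset\cH_1$ is the set of pairs satisfying \eqref{eq:masses}. Let $\Pi_n$ be the spectral projection of $H$ for the eigenvalue $2n+2$, $n\geq0$. The \emph{level distribution} of a function $u\neq0$ is the probability vector
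\[
p_n(u)=\frac{\|\Pi_nu\|_2^2}{\|u\|_2^2},\qquad n\geq0 .
\]
On $\cS_a$ the conserved energy reads
\begin{equation}\label{eq:energy}
E(\Phi)=\sum_{i=1}^2a_i\sum_{n\geq0}(n+1)p_n(\Phi_i)+\frac12\|\partial_z\Phi\|_2^2-B(\Phi),
\end{equation}
where
\[
B(\Phi)=\int_{\R^3}\Big(\frac{\mu_1}4|\Phi_1|^4+\frac{\mu_2}4|\Phi_2|^4+\beta|\Phi_1|^2|\Phi_2|^2\Big)\dd x .
\]
Since $|B(\Phi)|\leq C(a_1+a_2)\|\Phi\|_\infty^2$, the first term in \eqref{eq:energy} is almost constant for waves of small amplitude that vary slowly along the axis.

The variational theory of $E|_{\cS_a}$ is well developed. For the scalar attractive equation, Bellazzini et al.\ \cite{BBJV} found orbitally stable normalized ground states. A second positive solution was obtained in \cite{WeiWu,JeanjeanSong}, and the global set of positive solutions is studied in \cite{Zhong}. For \eqref{eq:system} with positive coefficients and small masses, Jia et al.\ \cite{JLL} constructed an orbitally stable set of normalized ground states. Tang, Sun and Liu \cite{TSL} recently constructed a solution at the mountain pass level that separates these ground states from the region of negative energy. The dynamical information in this theory comes from the conservation of $a_1$, $a_2$ and $E$. It is natural to ask whether these quantities are all that restricts the motion of mass and energy among the levels.

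Wave turbulence theory predicts one particular motion: the mass condenses in the lowest level while the excess energy moves to high levels \cite{CJPPR,AGMDP}. Rigorous results on energy transfer mostly concern tori. Colliander et al.\ \cite{CKSTT} obtained arbitrarily large growth of Sobolev norms on $\mathbb T^2$, and Guardia and Kaloshin \cite{GK} estimated the time needed. Unbounded orbits were constructed on $\R\times\mathbb T^2$ by Hani et al.\ \cite{HPTV}, and very recently on $\mathbb T^2$ by Chen \cite{Chen}; see also \cite{ChenNote}. Chaotic exchanges among finitely many resonant modes appear in \cite{GGMP}. Biasi and G\'erard \cite{BG} found cascades with condensation in specially designed resonant systems. Each of these works follows a particular transfer scenario. Moreover, the growth of a Sobolev norm does not determine where the bulk of the energy goes.

For harmonic traps, upper bounds on Sobolev norms are proved in \cite{PTV,DSZ}, and scattering with at least two free directions in \cite{ACS}. In the present geometry, Hani and Thomann \cite{HT} showed that small, axially localized solutions of the scalar equation follow the continuous resonant equation of \cite{FGH}. They asked whether Sobolev norms can grow for that equation. Schwinte and Thomann \cite{ST} found growth for a resonant system whose two couplings have opposite signs.

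We show that the conservation laws are the only restriction at large scales. Let $\cP$ be the set of probability measures on $[0,\infty)$ with finite mean. It carries the Wasserstein distance $W_1$, which is the $L^1(0,1)$ distance between quantile functions. The \emph{Poisson mixture} generated by $\nu\in\cP$ is
\[
\pi_n(\nu)=\int_0^\infty e^{-r}\frac{r^n}{n!}\dd\nu(r),\qquad n\geq0 .
\]
It has the same mean as $\nu$. We call a pair of curves $\nu_1,\nu_2\in C([0,1],\cP)$ \emph{balanced} if
\begin{equation}\label{eq:balance}
a_1\int_0^\infty r\dd\nu_1(s)+a_2\int_0^\infty r\dd\nu_2(s)\quad\text{is independent of }s\in[0,1].
\end{equation}

\begin{theorem}\label{thm:main}
Let $\mu_1,\mu_2,\beta\in\R\setminus\{0\}$ and $a\in(0,\infty)^2$, and let $(\nu_1,\nu_2)$ be balanced. For every $\eta>0$ there exist $T>0$ and a solution $\Phi\in C([0,T],\cH_2)$ of \eqref{eq:system}--\eqref{eq:masses} such that, for all $t\in[0,T]$,
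\begin{gather}
\sum_{i=1}^2\sum_{n\geq0}(n+1)\big|p_n(\Phi_i(t))-\pi_n(\nu_i(t/T))\big|<\eta,\label{eq:main}\\
\|\Phi(t)\|_\infty+\|\partial_z\Phi(t)\|_2<\eta.\label{eq:weak}
\end{gather}
The datum $\Phi(0)$ is a Schwartz function with compact support in $z$. If $\nu_1(0)$ and $\nu_2(0)$ are supported in $[0,R]$ and $\sigma\in\N$ is given, one may also require
\begin{equation}\label{eq:data}
\|\Phi(0)\|_{\cH_\sigma}^2\leq C_{\sigma,R}\,(a_1+a_2),
\end{equation}
where $C_{\sigma,R}$ depends only on $\sigma$ and $R$.
\end{theorem}

Thus energy can be moved upward, downward, or from one component to the other, in any order and according to any schedule. The Poisson smoothing disappears at large scales, where we obtain an exact characterization. Put $\nu^R[u]=\sum_np_n(u)\delta_{n/R}$.

\begin{corollary}\label{cor:class}
For $\nu_1,\nu_2\in C([0,1],\cP)$ the following are equivalent.
\begin{enumerate}
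\item[(i)] The pair $(\nu_1,\nu_2)$ is balanced.
\item[(ii)] There are solutions $\Phi^R$ of \eqref{eq:system}--\eqref{eq:masses} on intervals $[0,T_R]$, with $\|\Phi^R(t)\|_\infty+\|\partial_z\Phi^R(t)\|_2\leq1$, such that
\[
\lim_{R\to\infty}\ \sup_{s\in[0,1]}W_1\big(\nu^R[\Phi^R_i(sT_R)],\nu_i(s)\big)=0,\qquad i=1,2.
\]
\end{enumerate}
\end{corollary}

Consequently, no kinetic equation for these distributions, and no monotone entropy, can be valid for all solutions of small amplitude. The scenario of wave turbulence is one of the possible motions, and it can be carried to completion from uniformly smooth data.

\begin{corollary}\label{cor:cascade}
Let $\sigma,N\in\N$ and $\eta>0$. There is a solution of \eqref{eq:system}--\eqref{eq:masses} on some interval $[0,T]$, whose datum is as in Theorem~\ref{thm:main} and satisfies $\|\Phi(0)\|_{\cH_\sigma}^2\leq C_{\sigma,1}(a_1+a_2)$, such that for $i=1,2$
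\[
\Big|\sum_{n\geq0}np_n(\Phi_i(0))-1\Big|<\eta,\qquad
p_0(\Phi_i(T))>1-\eta,\qquad \sum_{n\geq N}np_n(\Phi_i(T))>1-\eta .
\]
\end{corollary}

The bound on the datum does not depend on $N$ or $\eta$. This has a consequence for infinite times.

\begin{corollary}\label{cor:generic}
For every datum in a dense $G_\delta$ subset of $\cS_a\cap\cH_\infty$, the solution of \eqref{eq:system} either blows up at a finite positive time or satisfies $\sup_{t\geq0}\|\Phi(t)\|_{\cH_\sigma}=\infty$ for every $\sigma>1$.
\end{corollary}

\begin{remark}
For positive coefficients and small masses, solutions starting near the ground states of \cite{JLL} are global and stay close to them in $\cH_1$ \cite[Theorem~1.2]{JLL}. Generic smooth solutions of this kind therefore satisfy the second alternative. Hence orbital stability fails in every $\cH_\sigma$ with $\sigma>1$.
\end{remark}

\begin{remark}
Deleting the second component from the proofs gives the same results for the scalar cubic equation of either sign. We obtain no estimate for $T$, and at fixed levels we reach only Poisson mixtures. Our data are not uniformly localized in $z$, so they lie outside the regime of \cite{HT}.
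\end{remark}

The proof rests on a one-dimensional effect. A wave packet of mass $m$ that passes another one at speed $c$ acts on it with strength $m/c$. Slow packets of negligible mass, which we call \emph{probes}, can therefore steer a heavy packet at rest. They are part of the initial datum.

Two difficulties arise. The first is that the self-interaction of a packet acts for a very long time and would destroy its transverse shape. We split every packet into short dense pulses. This leaves the mutual interactions unchanged and makes the self-interaction so strong that each transverse profile remains a Gaussian. Only the centers of the Gaussians then move. The second difficulty is that the heavy packet acts very strongly on each probe. We arrange its Gaussians along rapidly winding helices. If the probe takes from some helices exactly the energy that it gives to the others, it travels along a helix of the same pitch and acts identically on every cross section. This condition is the source of \eqref{eq:balance}.

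The fast helices are inspired by Nash's spirals \cite{Nash}. We also use the known structure of the lowest Landau level \cite{ABN,GHT,GGT}, the Dirac-Frenkel projection onto Gaussians \cite{Lubich}, multiphase geometric optics \cite{KSM,CDS}, and the Baire category approach of \cite{Hani,GG}.

Section~\ref{sec:prelim} collects facts on Gaussians and introduces the reduced system for their centers. Section~\ref{sec:control} steers this system along a prescribed curve. Section~\ref{sec:approx} passes from the reduced system to \eqref{eq:system}. Theorem~\ref{thm:main} and its corollaries are proved in Section~\ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}

Identify $y$ with $y_1+\ii y_2\in\CC$. Let $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ be the norm and inner product of $L^2(\R^2)$, the latter being linear in its first argument. The functions
\[
\phi_n(y)=(\pi n!)^{-1/2}y^ne^{-|y|^2/2},\qquad n\geq0,
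\]
are orthonormal, and $H\phi_n=(2n+2)\phi_n$. Their closed span $Y$, the lowest Landau level, consists of the $f\in L^2$ for which $e^{|y|^2/2}f$ is entire. Since $\sum_n|\phi_n(y)|^2=1/\pi$, we have $\|f\|_\infty\leq\pi^{-1/2}\|f\|$ on $Y$.

Let $Y_\sigma\subset Y$ be the subspace with norm $\|\langle y\rangle^\sigma f\|$. The $\phi_n$ are orthogonal in $Y_\sigma$, with norms comparable to $(n+1)^{\sigma/2}$. Hence $Y_\infty=\bigcap_\sigma Y_\sigma$ is the space of Schwartz functions in $Y$. The orthogonal projection $\Pi_Y$ onto $Y$ has a kernel of modulus $\pi^{-1}e^{-|y-y'|^2/2}$, so it is bounded for these weighted norms. For $f,g,h\in Y$ define
\begin{gather*}
\cT(f,g,h)=2\pi\,\Pi_Y(f\bar gh),\qquad V_fh=\cT(f,f,h),\\
\cN(f)=\cT(f,f,f)-\|f\|^2f .
\end{gather*}
The operator $V_f$ is self-adjoint on $Y$, and for $\sigma\geq0$
\begin{equation}\label{eq:tame}
\|\cT(f,g,h)\|_{Y_\sigma}\leq C_\sigma\|f\|\,\|g\|\,\|h\|_{Y_\sigma}.
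\end{equation}
For $f,g,h\in Y_\infty$ we have
\begin{equation}\label{eq:average}
\frac1\pi\int_0^\pi e^{\ii tH}\big(e^{-\ii tH}f\ \overline{e^{-\ii tH}g}\ e^{-\ii tH}h\big)\dd t=\frac1{2\pi}\cT(f,g,h).
\end{equation}
Indeed, for $(f,g,h)=(\phi_j,\phi_k,\phi_l)$ and $n=j-k+l$, the left side is $\Pi_n(\phi_j\bar\phi_k\phi_l)$, or zero if $n<0$. The product has angular momentum $n$, and the only functions of level $n$ with this angular momentum are the multiples of $\phi_n$.

For $\zeta\in\CC$ set
\[
e_\zeta=\sum_{n\geq0}\frac{\zeta^n}{\sqrt{n!}}\phi_n,\qquad e_\zeta'=\partial_\zeta e_\zeta,\qquad G_\zeta=e^{-|\zeta|^2/2}e_\zeta .
\]
Then $\langle e_\zeta,e_{\zeta'}\rangle=e^{\zeta\overline{\zeta'}}$, and the unit Gaussian $G_\zeta$ satisfies
\begin{equation}\label{eq:poisson}
|\langle G_\zeta,\phi_n\rangle|^2=\pi_n(\delta_{|\zeta|^2}),\qquad \langle HG_\zeta,G_\zeta\rangle=2+2|\zeta|^2 .
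\end{equation}
The set $\cM=\{\lambda e_\zeta\mid\lambda\in\CC\setminus\{0\},\ \zeta\in\CC\}$ is a smooth submanifold of $Y$. Its tangent space at $G=\lambda e_\zeta$ is spanned over $\CC$ by $e_\zeta$ and $e'_\zeta$. Let $P_G$ be the orthogonal projection onto this space. Finally, put
\[
\cK(\zeta)=\frac\ii2\,\zeta\, e^{-|\zeta|^2/2}.
\]
The map $\cK$ commutes with rotations. Both its modulus and its Lipschitz constant are at most $\frac12$.

\begin{lemma}\label{lem:gauss}
Let $G=\lambda e_\zeta\in\cM$.
\begin{enumerate}
\item[(i)] We have $\cN(G)=0$. The differential $\cN'(G)$ is complex linear and self-adjoint. It vanishes on the tangent space and is boundedly invertible on its orthogonal complement.
\item[(ii)] For $\zeta'\in\CC$, the coefficient of $e'_\zeta$ in $-\ii P_GV_{G_{\zeta'}}G$, with respect to the basis $(e_\zeta,e_\zeta')$, is $\lambda\cK(\zeta-\zeta')$.
\end{enumerate}
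\end{lemma}

\begin{proof}
The magnetic translation $f\mapsto e^{\ii\operatorname{Im}(\zeta'y)}f(y-\overline{\zeta'})$ is unitary on $L^2$, preserves $Y$, and commutes with $\cT$. It maps $e_\zeta$ to a multiple of $e_{\zeta+\zeta'}$. By this symmetry and homogeneity, we may take $G=\phi_0$ in (i), and $\lambda=1$, $\zeta'=0$ in (ii).

Integration in polar coordinates gives $V_{\phi_0}\phi_n=2^{-n}\phi_n$ and $\cT(\phi_0,h,\phi_0)=\langle\phi_0,h\rangle\phi_0$. Hence $\cN(\phi_0)=0$ and
\[
\cN'(\phi_0)h=2V_{\phi_0}h-h-\langle h,\phi_0\rangle\phi_0 .
\]
This operator annihilates $\phi_0$ and $\phi_1$, and for $n\geq2$ it multiplies $\phi_n$ by $2^{1-n}-1\leq-\frac12$. This proves (i).

For (ii), let $f=e'_\zeta-\bar\zeta e_\zeta$. Then $\langle e_w,f\rangle=(w-\zeta)e^{w\bar\zeta}$ for all $w\in\CC$. In particular, $f\perp e_\zeta$ and $\|f\|^2=e^{|\zeta|^2}$. Since $V_{\phi_0}e_\zeta=e_{\zeta/2}$, the coefficient is $-\ii\langle e_{\zeta/2},f\rangle/\|f\|^2=\cK(\zeta)$.
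\end{proof}

A \emph{configuration} is a finite family of \emph{beams}. Beam $j$ consists of a component $i(j)\in\{1,2\}$, a speed $c_j\in[0,1]$, a compact interval $I_j$, a density $0\leq\rho_j\in C_c^\infty(\operatorname{int}I_j)$ of mass $m_j=\int\rho_j>0$, and a smooth function $\zeta_j^0:I_j\to\CC$. The intervals $I_j$ are required to be pairwise disjoint. Given $\tau_*>0$, set
\[
S_j=\{(\tau,Z)\in[0,\tau_*]\times\R\mid Z-c_j\tau\in I_j\},\qquad D_j=\partial_\tau+c_j\partial_Z .
\]
A function on $I_j$, such as $\rho_j$, is extended to $S_j$ as a function of $Z-c_j\tau$. A term containing a density of beam $k$ is understood to vanish outside $S_k$. Distinct beams with equal speeds never meet. If $c_j\neq c_k$, then along a full characteristic of $D_j$
\begin{equation}\label{eq:crossing}
\int_\R\rho_k\dd\tau=\frac{m_k}{|c_j-c_k|}.
\end{equation}
Define the nonzero constants
\[
\gamma_{jj}=-\frac{\mu_{i(j)}}{2\pi},\qquad
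\gamma_{jk}=\begin{cases}-\mu_{i(j)}/\pi,& j\neq k,\ i(j)=i(k),\\ -\beta/\pi,& i(j)\neq i(k).\end{cases}
\]
The \emph{reduced system} of the configuration is
\begin{equation}\label{eq:reduced}
D_j\zeta_j=\sum_{k\neq j}\gamma_{jk}\rho_k\cK(\zeta_j-\zeta_k)\quad\text{in }S_j,\qquad \zeta_j|_{\tau=0}=\zeta_j^0 .
\end{equation}
For real functions $\lambda_j\in C^\infty(I_j)$ and $\varrho_j\in C_c^\infty(\operatorname{int}I_j)$, we also consider
\begin{equation}\label{eq:transport}
\ii D_ju_j=\gamma_{jj}\lambda_j\cN(u_j)+\sum_{k\neq j}\gamma_{jk}\varrho_kV_{u_k}u_j\quad\text{in }S_j,\qquad u_j|_{\tau=0}=G_{\zeta_j^0}.
\end{equation}

\begin{lemma}\label{lem:wp}
System \eqref{eq:reduced} has a unique smooth solution. System \eqref{eq:transport} has a unique solution $u_j\in C^\infty(S_j,Y_\infty)$, and $\|u_j\|\equiv1$.
\end{lemma}

\begin{proof}
Integrate along characteristics and apply the contraction principle in the supremum norm, with values in $\CC$ or in $Y_\sigma$. For \eqref{eq:reduced} the solution is global because $\cK$ is Lipschitz. In \eqref{eq:transport}, the inner product of the right side with $u_j$ is real, so $\|u_j\|=1$. By \eqref{eq:tame}, the $Y_\sigma$ norms then grow at most exponentially. The derivatives in $Z$ solve linear systems of the same type, and the derivatives in $\tau$ are given by the equations.
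\end{proof}

\section{Steering the reduced system}\label{sec:control}

Fix $d$ \emph{classes}. Class $\ell$ has a mass $M_\ell>0$ and is assigned to one of the two components. The probes will belong to the first component. Accordingly, we set $\gamma_\ell=-\mu_1/\pi$ if class $\ell$ is in the first component, and $\gamma_\ell=-\beta/\pi$ otherwise. Throughout this section,
\begin{equation}\label{eq:path}
r\in C([0,1],[0,\infty)^d),\qquad \sum_{\ell=1}^dM_\ell r_\ell(s)\ \text{ is independent of }s .
\end{equation}

Let $\kappa_0=\sum_\ell M_\ell|\gamma_\ell|$. For $\kappa\geq\kappa_0$ and $b\in\CC^d$, the contraction principle gives a unique solution $q=q_\kappa(b)\in\CC$ of
\begin{equation}\label{eq:lock}
\sum_{\ell=1}^dM_\ell\gamma_\ell\cK(q-b_\ell)=\ii\kappa q .
\end{equation}
This equation says that the points $b_\ell$ make a probe at $q$ rotate about the origin. The map $q_\kappa$ is real analytic and $1$-Lipschitz for the maximum norm, and $|q_\kappa|\leq\kappa_0/(2\kappa)$. Define vector fields on $\CC^d$ by
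\[
\cX_\kappa(b)_\ell=\gamma_\ell\cK\big(b_\ell-q_\kappa(b)\big),\qquad \cX_\infty(b)_\ell=\gamma_\ell\cK(b_\ell).
\]
They are bounded and Lipschitz uniformly in $\kappa$, and $\cX_\kappa\to\cX_\infty$ uniformly as $\kappa\to\infty$.

\begin{lemma}\label{lem:control}
For every $\eta>0$ there exist $\Theta>0$, a step function $\kappa:[0,\Theta]\to[\kappa_0,\infty)$, a continuous solution of $b'(\theta)=\cX_{\kappa(\theta)}(b(\theta))$, and an increasing homeomorphism $s:[0,\Theta]\to[0,1]$ such that
\[
\big||b_\ell(\theta)|^2-r_\ell(s(\theta))\big|<\eta\qquad\text{for all }\theta\in[0,\Theta]\text{ and all }\ell .
\]
\end{lemma}

\begin{proof}
After extending $r$ by constants, mollifying it and adding a small constant, we may assume that $r$ is smooth and positive on $[0,2]$. Write $\mathsf r(b)=(|b_\ell|^2)_\ell$. Let $\mathcal O\subset(0,\infty)^d$ be a compact neighborhood of $r([0,2])$.

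\smallskip\noindent\textbf{Step 1.}
We claim that there is $c_0>0$ with the following property. For all $\bar r\in\mathcal O$ and $s\in[0,2]$, there exist $b\in\CC^d$ and $\kappa\geq\kappa_0$ such that $\mathsf r(b)=\bar r$ and the derivative of $\mathsf r$ along $\cX_\kappa$ at $b$ equals $c_0r'(s)$.

Let $0<\varsigma\leq\min\{1,\frac12\min_{\mathcal O}\min_\ell\sqrt{\bar r_\ell}\}$. We look for $b$ in the form
\[
b_\ell=\operatorname{sgn}(\gamma_\ell)\sqrt{\bar r_\ell}\,e^{\ii\vartheta_\ell},\qquad|\vartheta_\ell|\leq\frac\pi4,
\]
and set $f_\ell=\gamma_\ell(b_\ell+\varsigma)e^{-|b_\ell+\varsigma|^2/2}$. There is $c_1>0$, independent of $\bar r$ and $\varsigma$, such that $\operatorname{Re}f_\ell\geq c_1$ for all these angles, and $\pm\operatorname{Im}f_\ell\geq c_1$ at $\vartheta_\ell=\pm\frac\pi4$. Fix $c_2>0$ with $c_2|r_\ell'|\leq c_1$ on $[0,2]$. By the intermediate value theorem, we can choose the angles so that $\operatorname{Im}f_\ell=c_2r'_\ell(s)$.

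By \eqref{eq:path}, the sum $\sum_\ell M_\ell f_\ell$ is then real, and it is at least $c_1\sum_\ell M_\ell$. Write it as $2\kappa\varsigma$. Once $\varsigma$ is fixed small enough, we have $\kappa\geq\kappa_0$, and \eqref{eq:lock} holds with $q=-\varsigma$. At $b$, the derivative of $|b_\ell|^2$ along $\cX_\kappa$ is
\[
2\operatorname{Re}\Big(\bar b_\ell\,\frac\ii2f_\ell\Big)=\varsigma\operatorname{Im}f_\ell=\varsigma c_2r_\ell'(s).
\]
The claim follows with $c_0=\varsigma c_2$.

\smallskip\noindent\textbf{Step 2.}
We construct a chain of short arcs that follows $r$. Call $\bar r$ \emph{nonresonant} if the numbers $\gamma_\ell e^{-\bar r_\ell/2}$ are rationally independent. Almost every $\bar r$ is nonresonant. For small $\delta>0$, let $s_0=0$ and choose a nonresonant $r^0$ with $|r^0-r(0)|<\delta$.

Suppose that $s_j<1$ and a nonresonant $r^j\in\mathcal O$ have been defined. Step~1, applied to $(r^j,s_j)$, gives a point $b^j$ and a field $\cX_{\kappa_j}$. Follow this field from $b^j$. Along the orbit, each nontrivial integer combination of the numbers $\gamma_\ell e^{-|b_\ell|^2/2}$ is an analytic function of time that is nonzero initially. Hence $\mathsf r(b)$ is nonresonant at all but countably many times. Stop at such a time $h_j\in[\delta,2\delta]$, call the endpoint $\hat b^{j+1}$, and put
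\[
r^{j+1}=\mathsf r(\hat b^{j+1}),\qquad s_{j+1}=s_j+c_0h_j .
\]
Taylor's formula gives $r^{j+1}-r(s_{j+1})=r^j-r(s_j)+O(\delta^2)$. We reach $s_j\geq1$ after $O(1/\delta)$ steps. Therefore, for small $\delta$, all $r^j$ lie in $\mathcal O$, and $\mathsf r(b)=r(s_j)+O(\delta)$ along the $j$th arc.

\smallskip\noindent\textbf{Step 3.}
It remains to join the arcs. The points $\hat b^j$ and $b^j$ lie on the same torus $\{\mathsf r=r^j\}$. On this torus $\cX_\infty$ generates a linear flow with the rationally independent frequencies $\frac12\gamma_\ell e^{-r^j_\ell/2}$. By Kronecker's theorem, the forward orbit of $\hat b^j$ enters any given neighborhood $U$ of $b^j$. Hence, for some large finite $\kappa$, the flow of $\cX_\kappa$ carries a neighborhood of $\hat b^j$ into $U$, and changes $\mathsf r$ by less than $\delta$ on the way. A neighborhood of $b^{j-1}$ is in turn carried into this neighborhood of $\hat b^j$ by the flow used in Step~2.

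Make these choices from the last arc to the first, taking all neighborhoods of diameter less than $\delta$. The trajectory starting at $b^0$ then satisfies $\mathsf r(b)=r(s_j)+O(\delta)$ on the $j$th arc and on the junction following it. Let $s$ map this time interval affinely onto $[s_j,\min\{s_{j+1},1\}]$. The lemma follows for small $\delta$.
\end{proof}

We now realize such a trajectory by a solution of \eqref{eq:reduced}, with probes of negligible size.

\begin{proposition}\label{prop:helix}
For all $\eta>0$ and $\sigma\in\N$ there exist a configuration and $\tau_*>0$ with the following properties.
\begin{enumerate}
\item[(i)] The beams at rest are divided into $d$ classes. Those of class $\ell$ belong to the component assigned to $\ell$, have total mass $M_\ell$, and satisfy
\[
\big||\zeta_j(\tau,Z)|^2-r_\ell(\tau/\tau_*)\big|<\eta\quad\text{in }S_j .
\]
\item[(ii)] The moving beams satisfy $\sum_{c_j>0}m_j(1+\max|\zeta_j^0|^2)^\sigma<\eta$.
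\end{enumerate}
\end{proposition}

\begin{proof}
Take $\Theta,\kappa,b,s$ from Lemma~\ref{lem:control} with accuracy $\eta/2$. We shall first choose a large $\omega\geq\max\kappa$, then a large $L\in\N$, and finally $\tau_*$.

\smallskip\noindent\textbf{Step 1.}
We define the beams. For $n=1,\dots,L$, place $d$ beams at rest on disjoint intervals inside the cell $(\frac{n-1}L,\frac nL)$. The beam $(n,\ell)$ has class $\ell$, mass $M_\ell/L$, and the constant initial value $e^{\ii\omega n/L}b_\ell(0)$.

Choose a partition $0=\theta_0<\dots<\theta_J=\Theta$ that contains the jumps of $\kappa$ and satisfies $h_j:=\theta_j-\theta_{j-1}\leq1/L$. Let $\kappa_j$ be the value of $\kappa$ on $(\theta_{j-1},\theta_j)$, and let $q_j=q_{\kappa_j}(b(\theta_{j-1}))$. For $j=1,\dots,J$, the $j$th probe is a beam of the first component with
\[
c_j=\frac{\kappa_j}\omega,\qquad m_j=c_jh_j,\qquad I_j=[-c_js_j\tau_*-1,\,-c_js_j\tau_*].
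\]
Here the numbers $s_j\in(s(\theta_{j-1}),s(\theta_j))$ are chosen so that the products $c_js_j$ are distinct. Probe $j$ meets the region $0\leq Z\leq1$ only at times in $[s_j\tau_*,s_j\tau_*+2/c_j]$. For large $\tau_*$, these time intervals are disjoint and lie in $(0,\tau_*)$, and the $I_j$ are disjoint.

\smallskip\noindent\textbf{Step 2.}
The probes may cross one another before they reach $Z=0$, and their initial values must compensate for this. In the half-plane $Z\leq0$ only probes are present, and all their speeds are positive. We can therefore solve the equations in \eqref{eq:reduced} there, for all $\tau\in\R$, using $Z$ as the evolution variable and prescribing $\zeta_j=q_j$ on $Z=0$. Define $\zeta_j^0$ as the trace of this solution on $\tau=0$. Backward characteristics do not leave the half-plane. By uniqueness, the solution of the Cauchy problem \eqref{eq:reduced} satisfies $\zeta_j=q_j$ on $Z=0$.

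By \eqref{eq:crossing},
\[
|\zeta_j^0-q_j|\leq C\sum_{k:\,\kappa_k\neq\kappa_j}\frac{\kappa_kh_k}{|\kappa_j-\kappa_k|}.
\]
Since $\kappa$ takes finitely many values, the right side is bounded independently of $\omega$, $L$ and $\tau_*$. The total mass of the probes is at most $\Theta\max\kappa/\omega$. Hence (ii) holds for large $\omega$. We now fix such an $\omega$. The constants below may depend on it, but not on $L$ or $\tau_*$.

\smallskip\noindent\textbf{Step 3.}
We compare the solution with the helices. Let $\mathsf e_j$ be the maximum of $|\zeta_{(n,\ell)}-e^{\ii\omega n/L}b_\ell(\theta_j)|$ over all beams at rest, just after probe $j$ has passed them. Let $\mathsf f_{j,n}$ be the maximum of $|\zeta_j-e^{\ii\omega n/L}q_j|$ on $S_j\cap\{Z=n/L\}$. Then $\mathsf e_0=0$ and $\mathsf f_{j,0}=0$.

By \eqref{eq:crossing}, the values of a beam at rest change by $O(1/L)$ during the passage of one probe. The values of a probe change by $O(1/L)$ across one cell. Hence, wherever probe $j$ meets the beam $(n,\ell)$,
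\begin{equation}\label{eq:meet}
\cK(\zeta_j-\zeta_{(n,\ell)})=e^{\ii\omega n/L}\cK\big(q_j-b_\ell(\theta_{j-1})\big)+O\big(\mathsf e_{j-1}+\mathsf f_{j,n-1}+L^{-1}\big).
\end{equation}
Integrate \eqref{eq:reduced} along a characteristic of probe $j$ across the $n$th cell. By \eqref{eq:crossing} and \eqref{eq:lock}, the main term in \eqref{eq:meet} contributes
\[
\frac{e^{\ii\omega n/L}}{c_jL}\,\ii\kappa_jq_j=\frac{\ii\omega}Le^{\ii\omega n/L}q_j
=\big(e^{\ii\omega n/L}-e^{\ii\omega(n-1)/L}\big)q_j+O(L^{-2}).
\]
It follows that
\[
\mathsf f_{j,n}\leq\mathsf f_{j,n-1}+\frac CL\big(\mathsf e_{j-1}+\mathsf f_{j,n-1}+L^{-1}\big),
\]
and so $\mathsf f_{j,n}\leq C(\mathsf e_{j-1}+L^{-1})$ for all $n\leq L$.

Next, integrate \eqref{eq:reduced} for the beam $(n,\ell)$ during the passage of probe $j$. Since $m_j/c_j=h_j$ and $\cK$ is odd, the main term contributes
\[
h_je^{\ii\omega n/L}\gamma_\ell\cK\big(b_\ell(\theta_{j-1})-q_j\big)
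=e^{\ii\omega n/L}\big(b_\ell(\theta_j)-b_\ell(\theta_{j-1})\big)+O(h_j^2).
\]
Thus $\mathsf e_j\leq\mathsf e_{j-1}+Ch_j(\mathsf e_{j-1}+L^{-1})$. As $\sum_jh_j=\Theta$, we obtain $\mathsf e_j\leq C/L$.

Put $s_0=0$ and $s_{J+1}=1$. For $\tau/\tau_*\in[s_j,s_{j+1}]$ we have shown that $|\zeta_{(n,\ell)}|=|b_\ell(\theta_j)|+O(1/L)$. On the same interval, $|\tau/\tau_*-s(\theta_j)|\to0$ uniformly as $L\to\infty$. Therefore (i) follows from Lemma~\ref{lem:control} and the uniform continuity of $r$.
\end{proof}

\section{From the reduced system to exact solutions}\label{sec:approx}

In this section a configuration and $\tau_*$ are fixed, and $\zeta$ is the solution of \eqref{eq:reduced}. All constants may depend on them. We first show that a strong self-interaction keeps the profiles Gaussian.

\begin{lemma}\label{lem:adiabatic}
Let $u$ solve \eqref{eq:transport} with $\lambda_j\equiv\Lambda$ and $\varrho_j=\rho_j$. There are smooth real functions $\vartheta_j$ on $S_j$ such that, for all large $\Lambda$,
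\[
\max_j\sup_{S_j}\|u_j-e^{\ii\vartheta_j}G_{\zeta_j}\|\leq C/\Lambda .
\]
\end{lemma}

\begin{proof}
Write $\mathcal C_j(u)=\sum_{k\neq j}\gamma_{jk}\rho_kV_{u_k}u_j$. Consider the projected system
\begin{equation}\label{eq:projected}
\ii D_jG_j=P_{G_j}\mathcal C_j(G),\qquad G_j|_{\tau=0}=G_{\zeta_j^0},
\end{equation}
for unit vectors $G_j\in\cM$. By Lemma~\ref{lem:gauss}(ii), its $e'$-component is \eqref{eq:reduced}. The other component is a linear equation for the amplitude, which preserves $\|G_j\|$ because $\langle\mathcal C_j(G),G_j\rangle$ is real. Thus \eqref{eq:projected} has a smooth solution $G_j=e^{\ii\vartheta_j}G_{\zeta_j}$.

Let $P_j=P_{G_j}$, $\mathcal L_j=\gamma_{jj}\cN'(G_j)$ and $\mathcal Q_j=\frac12\gamma_{jj}\cN''(G_j)$. By Lemma~\ref{lem:gauss}(i), $\mathcal L_j$ has an inverse on the range of $1-P_j$. This inverse depends smoothly on $(\tau,Z)$ in operator norm, since $\cN$ is a bounded polynomial map on $Y$. We look for an approximate solution
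\[
\tilde u_j=G_j+\Lambda^{-1}(U_j+X_j)+\Lambda^{-2}\widehat U_j,\qquad P_jU_j=P_j\widehat U_j=0,\quad P_jX_j=X_j .
\]
The terms of order $\Lambda$ in \eqref{eq:transport} vanish because $\cN(G_j)=0$. By \eqref{eq:projected}, those of order one vanish if $\mathcal L_jU_j=-(1-P_j)\mathcal C_j(G)$, and this defines $U_j$. The terms of order $\Lambda^{-1}$ vanish if
\begin{equation}\label{eq:second}
\mathcal L_j\widehat U_j=\ii D_j(U_j+X_j)-\mathcal Q_j(U_j+X_j,U_j+X_j)-\mathcal C_j'(G)(U+X).
\end{equation}
This equation can be solved for $\widehat U_j$ if $P_j$ annihilates the right side.

Differentiating the identity $\cN=0$ twice along a curve in $\cM$ shows that $\mathcal Q_j(X_j,X_j)$ lies in the range of $\mathcal L_j$. Hence $P_j\mathcal Q_j(X_j,X_j)=0$. The solvability condition is therefore a real linear, inhomogeneous transport system with smooth coefficients for the coordinates of $X_j$ in the basis $(e_{\zeta_j},e'_{\zeta_j})$. We solve it with zero data and then obtain $\widehat U_j$ from \eqref{eq:second}. The beams are disjoint for small $\tau$, so all correctors vanish there. Thus $\tilde u$ has the same data as $u$ and solves \eqref{eq:transport} up to $O(\Lambda^{-2})$ in $Y$.

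Let $R_j=u_j-\tilde u_j$ and $\mathsf e(\tau)=\max_j\sup_Z\|R_j(\tau,Z)\|$. Since $\tilde u_j-G_j=O(\Lambda^{-1})$,
\[
\ii D_jR_j=\Lambda\mathcal L_jR_j+O\big(\mathsf e+\Lambda\mathsf e^2+\Lambda^{-2}\big).
\]
The operator $\mathcal L_j$ is self-adjoint, so the first term does not contribute to $D_j\|R_j\|^2$. As long as $\mathsf e\leq\Lambda^{-1}$, Gronwall's lemma gives $\mathsf e\leq C\Lambda^{-2}$. For large $\Lambda$, this bound extends to $[0,\tau_*]$ by continuity.
\end{proof}

The envelope system of \eqref{eq:system} contains no large parameter. It reads
\begin{equation}\label{eq:envelope}
\ii D_jg_j=\gamma_{jj}\cT(g_j,g_j,g_j)+\sum_{k\neq j}\gamma_{jk}V_{g_k}g_j .
\end{equation}
We produce the parameter $\Lambda$ by splitting each beam into pulses.

\begin{lemma}\label{lem:pulses}
For every $\eta>0$, system \eqref{eq:envelope} has a solution $g_j=\alpha_jv_j$ with the following properties. The function $\alpha_j\in C_c^\infty(\operatorname{int}I_j)$ is real and $\int\alpha_j^2=m_j$. The profile $v_j\in C^\infty(S_j,Y_\infty)$ satisfies $\|v_j\|=1$ and $v_j|_{\tau=0}=G_{\zeta_j^0}$. Moreover, for all $\tau\in[0,\tau_*]$,
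\begin{equation}\label{eq:pulses}
\sum_j\int_\R\alpha_j^2\min_{\vartheta\in\R}\|v_j-e^{\ii\vartheta}G_{\zeta_j}\|\dd Z<\eta .
\end{equation}
\end{lemma}

\begin{proof}
Fix $\Lambda>\max_j\|\rho_j\|_\infty$ so large that the error in Lemma~\ref{lem:adiabatic}, multiplied by $\sum_jm_j$, is less than $\eta/2$. Let $u$ be the corresponding solution. Constants may now depend on $\Lambda$.

Divide $I_j$ into $N$ equal intervals. Choose a smooth $\alpha_j$ that vanishes near their endpoints, satisfies $0\leq\alpha_j^2\leq\Lambda$, and is such that $\alpha_j^2$ and $\rho_j$ have the same integral over each of them. By smoothing indicator functions, we can also arrange that the set $\{0<\alpha_j^2<\Lambda\}$ has measure at most $1/N$. The primitive of $\alpha_j^2-\rho_j$ is then $O(1/N)$ uniformly.

Let $w$ solve \eqref{eq:transport} with $\lambda_j=\varrho_j=\alpha_j^2$, and put $v_j=e^{-\ii\gamma_{jj}\alpha_j^2\tau}w_j$. Since $D_j\alpha_j=0$ and $\|w_j\|=1$, the functions $g_j=\alpha_jv_j$ solve \eqref{eq:envelope}.

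Let $\mathsf e(\tau)$ be the maximum of $\|w_j-u_j\|$ at time $\tau$, taken over all $j$ and all points where $\alpha_j^2=\Lambda$. Along a characteristic of $D_j$ on which $\alpha_j^2=\Lambda$,
\begin{align*}
\ii D_j(w_j-u_j)={}&\gamma_{jj}\Lambda\big(\cN(w_j)-\cN(u_j)\big)
+\sum_{k\neq j}\gamma_{jk}\alpha_k^2\big(V_{w_k}w_j-V_{u_k}u_j\big)\\
&+\sum_{k\neq j}\gamma_{jk}(\alpha_k^2-\rho_k)V_{u_k}u_j .
\end{align*}
Only beams with $c_k\neq c_j$ contribute to the sums. The first line on the right is bounded. It is $O(\mathsf e)$ except when $0<\alpha_k^2<\Lambda$ for some $k$, which happens on a set of times of measure $O(1/N)$. In the second line, $V_{u_k}u_j$ is smooth and independent of $N$. An integration by parts shows that the time integral of this line is $O(1/N)$. Hence
\[
\mathsf e(\tau)\leq\frac CN+C\int_0^\tau\mathsf e(\tau')\dd\tau',
\]
and $\mathsf e\leq C/N$. The sets $\{0<\alpha_j^2<\Lambda\}$ contribute $O(1/N)$ to \eqref{eq:pulses}. The lemma follows for large $N$.
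\end{proof}

For the last step, recall that the norm of $\cH_2$ is equivalent to $\|u\|_{H^2}+\||y|^2u\|_2$. Thus $\cH_2$ is an algebra contained in $L^\infty$, and multiplication by a function in $W^{2,\infty}$ is bounded on it. By Duhamel's formula, \eqref{eq:system} is locally well posed in $\cH_2$, and a solution continues as long as this norm stays bounded. The masses and the energy are conserved.

\begin{proposition}\label{prop:optics}
Let $g$ be as in Lemma~\ref{lem:pulses}, and let $\xi_j=c_j/2$. For all small $\eps>0$, the solution of \eqref{eq:system} with datum
\begin{equation}\label{eq:datum}
\Phi_i(0,y,z)=\sqrt\eps\sum_{i(j)=i}e^{\ii\xi_jz}g_j(0,\eps z)(y)
\end{equation}
exists on $[0,\tau_*/\eps]$. On this interval, $\|\Phi(t)\|_\infty\leq C\sqrt\eps$ and
\begin{equation}\label{eq:optics}
\|\Pi_n\Phi_i(t)\|_2^2=\sum_{i(j)=i}\int_\R|\langle g_j(\eps t,Z),\phi_n\rangle|^2\dd Z+O(\eps),
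\end{equation}
uniformly in $t$ and $n$.
\end{proposition}

\begin{proof}
Call a function $F(t,\tau,Z)$ with values in $\mathscr S(\R^2)$ \emph{admissible} if it is supported in a fixed compact set in $Z$, and if all its derivatives in $(\tau,Z)$ are bounded in $\mathscr S(\R^2)$ uniformly for $t\geq0$ and $\tau\in[0,\tau_*]$. For such $F$ and $\xi\in\R$, set
\[
\cE_\xi[F](t,y,z)=\sqrt\eps\,e^{\ii(\xi z-\xi^2t)}\big(e^{-\ii tH}F(t,\eps t,\eps z)\big)(y).
\]
This function is $O(1)$ in $\cH_2$ and $O(\sqrt\eps)$ in $W^{2,\infty}$. A direct computation gives
\begin{equation}\label{eq:packet}
(\ii\partial_t-A)\cE_\xi[F]=\cE_\xi\big[\ii\partial_tF+\ii\eps(\partial_\tau+2\xi\partial_Z)F+\eps^2\partial_Z^2F\big].
\end{equation}
Write \eqref{eq:system} as $(\ii\partial_t-A)\Phi_i=\mathcal F_i(\Phi)$, where
\[
\mathcal F_i(\Phi)=-\big(\mu_i|\Phi_i|^2+2\beta|\Phi_{3-i}|^2\big)\Phi_i .
\]
For $\Psi_i=\sum_{i(j)=i}\cE_{\xi_j}[g_j]$ we have
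\[
\mathcal F_i(\Psi)=\eps\sum_{i(j)=i(k),\ i(l)=i}\varkappa\,\cE_{\xi_j-\xi_k+\xi_l}\big[e^{\ii\Omega t}F_{jkl}\big].
\]
Here $\varkappa=-\mu_i$ if $i(j)=i$ and $\varkappa=-2\beta$ otherwise, while
\[
\Omega=2(\xi_j-\xi_k)(\xi_l-\xi_k),\qquad
F_{jkl}=e^{\ii tH}\big(e^{-\ii tH}g_j\,\overline{e^{-\ii tH}g_k}\,e^{-\ii tH}g_l\big).
\]
The function $F_{jkl}$ is admissible and $\pi$-periodic in $t$. By \eqref{eq:average}, its mean is $\frac1{2\pi}\cT(g_j,g_k,g_l)$.

Distinct beams with equal speeds have disjoint supports. Hence a nonzero term has $\Omega=0$ only if $j=k$ or $l=k$. The means of these terms add up to the right side of \eqref{eq:envelope}. For the other terms, $0<|\Omega|\leq\frac12$, so $e^{\ii\pi\Omega}\neq1$. Splitting the integral into periods and summing a geometric series, we see that
\[
\chi_{jkl}=-\ii\varkappa\int_0^t\Big(e^{\ii\Omega t'}F_{jkl}(t',\tau,Z)-\frac{\mathbf 1_{\{\Omega=0\}}}{2\pi}\cT(g_j,g_k,g_l)\Big)\dd t'
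\]
is admissible in every case. Put $\widetilde\Psi_i=\Psi_i+\eps\sum\cE_{\xi_j-\xi_k+\xi_l}[\chi_{jkl}]$, with the same range of summation as above. Then $\widetilde\Psi(0)=\Phi(0)$, and $\mathcal F_i(\widetilde\Psi)-\mathcal F_i(\Psi)=O(\eps^2)$ in $\cH_2$. By \eqref{eq:envelope} and \eqref{eq:packet},
\[
\big\|(\ii\partial_t-A)\widetilde\Psi_i-\mathcal F_i(\widetilde\Psi)\big\|_{\cH_2}\leq C\eps^2 .
\]
Therefore $\mathsf e(t)=\|\Phi(t)-\widetilde\Psi(t)\|_{\cH_2}$ satisfies
\[
\mathsf e(t)\leq C\int_0^t\big(\eps\,\mathsf e+\sqrt\eps\,\mathsf e^2+\mathsf e^3+\eps^2\big)\dd t' .
\]
As long as $\mathsf e\leq\sqrt\eps$ and $t\leq\tau_*/\eps$, Gronwall's lemma gives $\mathsf e\leq C\eps$. For small $\eps$, the solution thus exists up to time $\tau_*/\eps$, and $\|\Phi-\Psi\|_{\cH_2}\leq C\eps$. This gives the bound in $L^\infty$.

Finally, expand $\|\Pi_n\Psi_i(t)\|_2^2$. A cross term between two beams vanishes if their speeds are equal. Otherwise it contains the factor $e^{\ii(\xi_j-\xi_k)Z/\eps}$ and is $O(\eps)$ after an integration by parts. This proves \eqref{eq:optics}.
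\end{proof}

\section{Proof of Theorem 1.1}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We construct a sequence of solutions indexed by $N\geq2$. Below, $o(1)$ refers to $N\to\infty$ and is uniform in time. We may assume $\sigma\geq1$.

\smallskip\noindent\textbf{Step 1.}
We discretize the curves. For $i=1,2$ and $l=1,\dots,N$, let $r_{(i,l)}(s)$ be the mean of the quantile function of $\nu_i(s)$ over $(\frac{l-1}N,\frac lN)$. These functions are continuous in $s$. The measure $\frac1N\sum_l\delta_{r_{(i,l)}(s)}$ has the same mean as $\nu_i(s)$. It converges to $\nu_i(s)$ in $W_1$, uniformly in $s$, because the quantile functions form a compact subset of $L^1(0,1)$.

Assign the class $(i,l)$ to component $i$ and give it the mass $(1-\frac1N)\frac{a_i}N$. Then \eqref{eq:path} follows from \eqref{eq:balance}. Apply Proposition~\ref{prop:helix} with accuracy $\min\{1,a_1\}/N$. The total mass in component $i$ is now smaller than $a_i$, by at most $a_i/N$. We supply the missing masses by two further beams at rest, with $\zeta^0=0$, placed to the left of all the others. They meet no other beam for $\tau\geq0$.

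\smallskip\noindent\textbf{Step 2.}
Apply Lemma~\ref{lem:pulses} with accuracy $1/N$. Then apply Proposition~\ref{prop:optics} with a sufficiently small $\eps=\eps(N)$, and put $T=\tau_*/\eps$. The terms in \eqref{eq:datum} have disjoint supports, so $\Phi(0)\in\cS_a$. The datum is a Schwartz function with compact support in $z$, and $\|\Phi(t)\|_\infty=o(1)$.

The function $r\mapsto e^{-r}r^n/n!$ is $1$-Lipschitz, and the beams outside the classes have total mass $o(1)$. Hence \eqref{eq:optics}, \eqref{eq:pulses}, \eqref{eq:poisson} and Proposition~\ref{prop:helix}(i) give, for each $n$,
\begin{equation}\label{eq:pointwise}
p_n(\Phi_i(t))=\pi_n(\nu_i(t/T))+o(1).
\end{equation}

For fixed $N$ and every integer $\sigma'\geq0$,
\[
\lim_{\eps\to0}\|\Phi(0)\|_{\cH_{\sigma'}}^2=\sum_j\int\alpha_j^2\,\big\langle(H+\xi_j^2)^{\sigma'}G_{\zeta_j^0},G_{\zeta_j^0}\big\rangle\dd Z .
\]
By \eqref{eq:poisson}, the inner product is at most $C_{\sigma'}(1+|\zeta_j^0|^2)^{\sigma'}$. For $\sigma'\leq\sigma$, the probes therefore contribute $o(1)$, by Proposition~\ref{prop:helix}(ii). If the measures $\nu_i(0)$ are supported in $[0,R]$, then $|\zeta_j^0|^2\leq R+1$ for all beams at rest, and \eqref{eq:data} follows for large $N$. In every case, taking $\sigma'=1$ gives
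\begin{equation}\label{eq:initial}
\frac12\|\Phi(0)\|_{\cH_1}^2=\sum_{i=1}^2a_i\sum_{n\geq0}(n+1)\pi_n(\nu_i(0))+o(1).
\end{equation}

\smallskip\noindent\textbf{Step 3.}
We use the conservation of energy to strengthen \eqref{eq:pointwise}. Since $B(\Phi(t))=o(1)$, it follows from \eqref{eq:energy}, \eqref{eq:initial} and \eqref{eq:balance} that, for every $s\in[0,1]$,
\begin{equation}\label{eq:moments}
\sum_{i,n}a_i(n+1)p_n(\Phi_i(t))+\frac12\|\partial_z\Phi(t)\|_2^2=\sum_{i,n}a_i(n+1)\pi_n(\nu_i(s))+o(1).
\end{equation}
Take any times $t_N\in[0,T]$, and pass to a subsequence along which $t_N/T\to s$. By \eqref{eq:pointwise}, $p_n(\Phi_i(t_N))\to\pi_n(\nu_i(s))$ for each $n$. Fatou's lemma and \eqref{eq:moments} show that $\|\partial_z\Phi(t_N)\|_2\to0$ and that the sums converge. By Scheff\'e's lemma,
\[
\sum_{i,n}(n+1)\big|p_n(\Phi_i(t_N))-\pi_n(\nu_i(s))\big|\to0 .
\]
The same lemma gives $\pi(\nu_i(t_N/T))\to\pi(\nu_i(s))$ in this weighted norm. As the times $t_N$ were arbitrary, \eqref{eq:main} and \eqref{eq:weak} hold on all of $[0,T]$ for large $N$.
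\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:class}]
Assume (ii). By \eqref{eq:energy}, the oscillation in time of $\sum_{i,n}a_inp_n(\Phi_i^R(t))$ is bounded independently of $R$. Dividing by $R$ and passing to the limit gives \eqref{eq:balance}.

Assume (i). Apply Theorem~\ref{thm:main} with $\eta=1$ to the images of $\nu_1,\nu_2$ under the map $r\mapsto Rr$. If $\mathsf X$ is a Poisson variable with mean $Rr$, the expectation of $|\mathsf X/R-r|$ is at most $\sqrt{r/R}$. Together with \eqref{eq:main}, this yields
\[
W_1\big(\nu^R[\Phi_i^R(sT_R)],\nu_i(s)\big)\leq\frac1R+\frac1{\sqrt R}\int_0^\infty\sqrt r\dd\nu_i(s).
\]
The right side tends to zero uniformly in $s$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cascade}]
For $R>1$, let
\[
\nu_1(s)=\nu_2(s)=(1-s)\delta_1+s\Big(\big(1-R^{-1}\big)\delta_0+R^{-1}\delta_R\Big).
\]
All these measures have mean one. We have $\pi_0(\nu_i(1))\geq1-R^{-1}$, and
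\[
\sum_{n\geq N}n\pi_n(\nu_i(1))=\sum_{n\geq N-1}e^{-R}\frac{R^n}{n!}\to1\quad\text{as }R\to\infty .
\]
Fix $R$ large and apply Theorem~\ref{thm:main} with accuracy $\eta/2$. Since $\nu_i(0)=\delta_1$, the constant in \eqref{eq:data} is $C_{\sigma,1}$.
\end{proof}

For the last corollary we use the standard Cauchy theory in the energy space \cite[Section~9.2]{Cazenave}, whose proof applies to systems without change. Every datum in $\cH_1$ generates a maximal solution. Solutions are unique in the class $L^\infty_t\cH_1$, and the $\cH_1$ norm diverges at a finite maximal time.

\begin{proof}[Proof of Corollary~\ref{cor:generic}]
For $\sigma>1$ and $M\in\N$, let $F_{\sigma,M}\subset\cH_1$ be the set of data whose solution exists for all $t\geq0$ and satisfies $\|\Phi(t)\|_{\cH_\sigma}\leq M$. This set is invariant under the axial translations $\mathsf t_Lu(y,z)=u(y,z-L)$.

It is also weakly sequentially closed in $\cH_1$. Indeed, consider a weakly convergent sequence of data in $F_{\sigma,M}$. The solutions are bounded in $\cH_1$, and their time derivatives are bounded in the dual space. Along a subsequence they converge weakly at each time, and strongly in $L^4_{\rm loc}$ locally uniformly in time. The limit solves \eqref{eq:system} and obeys the same bound. By uniqueness, it is the solution generated by the limiting datum.

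Hence $F_{\sigma,M}$ meets the complete metric space $X=\cS_a\cap\cH_\infty$ in a closed set. Suppose that this set has an interior point $\Phi^0$ in $X$. By density, we may assume that $\Phi^0$ has compact support in $z$. There are $\sigma'\in\N$ and $\delta_0>0$ such that every element of $X$ within distance $\delta_0$ of $\Phi^0$ in $\cH_{\sigma'}$ belongs to $F_{\sigma,M}$.

Let $\Psi$ be given by Corollary~\ref{cor:cascade} with masses $\delta a$, regularity index $\sigma'$, accuracy $\frac12$ and level $N$. For large $L$, the datum
\[
\sqrt{1-\delta}\,\Phi^0+\mathsf t_L\Psi(0)
\]
lies in $X$. Its distance from $\Phi^0$ in $\cH_{\sigma'}$ is $O(\sqrt\delta)$, uniformly in $N$ and $L$. Fix $\delta$ so small that it belongs to $F_{\sigma,M}$. Applying $\mathsf t_{-L}$ and letting $L\to\infty$, we find $\Psi(0)\in F_{\sigma,M}$. Since $A\geq H$ and the two operators commute,
\[
M^2\geq\|\Psi(T)\|_{\cH_\sigma}^2\geq\delta a_1\sum_{n\geq N}n^\sigma p_n(\Psi_1(T))\geq\frac{\delta a_1}2N^{\sigma-1}.
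\]
This is false for large $N$. Thus $F_{\sigma,M}\cap X$ is nowhere dense in $X$. Baire's theorem, applied to all rational $\sigma>1$ and all $M\in\N$, completes the proof.
\end{proof}

\section{Conclusion}

For solutions of \eqref{eq:system} with small amplitude and slow axial variation, the two masses and the total energy are the only constraints on the large-scale evolution of the level distributions. Every continuous evolution that respects them is approximated by exact solutions, and at fixed levels the same is true within the class of Poisson mixtures. This includes complete direct cascades with condensation, their reversals, and complete transfers of excitation energy between the components. It also shows that the orbital stability of the normalized ground states cannot be strengthened beyond the energy space.

Two questions are left open. The first is whether Theorem~\ref{thm:main} extends from Poisson mixtures to all level distributions. The second is whether a single solution can lose a fixed amount of energy to infinitely high levels as $t\to\infty$.

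\end{document}
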